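\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\sL}{\mathsf L}
\newcommand{\sR}{\mathsf R}
\newcommand{\Reff}{R_{\mathrm{eff}}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Glass phase of the DG model]{Glass phase in the two-dimensional integer-valued Gaussian model on a random substrate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the nearest-neighbor integer-valued Gaussian model (DG model) in a square box of $\Z^2$, with the height at~$x$ confined to $a_x+\Z$ for independent uniform shifts~$a_x$. The renormalization group theory of Cardy and Ostlund predicts that this surface is a glass exactly when the inverse temperature obeys $\beta>\pi$. We establish glassy behavior in the whole of this range. For each $\beta>\pi$ we prove that the macroscopic stiffness is not self-averaging, that the field and its squared width have no free-field limit under piecewise constant boundary values, and that disorder covariances along the boundary grow at least as a squared logarithm, with coefficient $(1-\pi/\beta)/(2\pi^2)$. We also show that typical thermal correlations decay with a larger exponent than their means; along the boundary for $\beta>\pi$ and in the bulk for $\beta>2\pi$. The proofs are non-perturbative. They compare exact formulas for mean free energies with inequalities that hold for every substrate.
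\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{The model and the conjectured transition}
This paper concerns a crystal surface lying on a disordered substrate. Let $\Lambda_N:=\{1,\dots,N\}^2$ and write $\partial\Lambda_N$ for the set of vertices outside~$\Lambda_N$ with a neighbor in~$\Lambda_N$. Given a substrate $a\in\R^{\Lambda_N}$, a boundary condition $b\colon\partial\Lambda_N\to\Z$ and an inverse temperature $\beta>0$, the heights $\{\phi_x\colon x\in\Lambda_N\}$ have the law
\begin{equation}
\label{E:model}
P^{a,b}_{N,\beta}(\dd\phi):=\frac1{Z^{b}}\exp\Bigl\{-\frac\beta2\sum_{\{x,y\}}(\phi_x-\phi_y)^2\Bigr\}\prod_{x\in\Lambda_N}\nu(\dd\phi_x-a_x).
\end{equation}
Here $\nu$ is the counting measure on~$\Z$, the sum is over the nearest-neighbor edges that meet~$\Lambda_N$, we set $\phi:=b$ on~$\partial\Lambda_N$, and $Z^b=Z^b(a)$ is the partition function. The choice $a=0$ gives the usual DG model. We take the $a_x$'s independent and uniform on~$[0,1)$.

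Two kinds of averages appear. We write $\langle-\rangle^b$ for the expectation under~\eqref{E:model}, omit the superscript when $b=0$, and put $\langle X;Y\rangle:=\langle XY\rangle-\langle X\rangle\langle Y\rangle$. The symbols $\PP$, $\E$, $\Var$ and $\Cov$ refer to the substrate. We let $G$ be the inverse of the operator $(-\Delta\phi)_x:=\sum_{y\sim x}(\phi_x-\phi_y)$ on~$\Lambda_N$ with zero boundary values. Constants may depend on~$\beta$ unless they are called absolute.

Our starting point is the work of Biskup and Huang~\cite{BH} on hierarchical DG models. They describe a phase, governed by a non-trivial renormalization group fixed point, in which the surface is delocalized and yet feels the periodicity of~$\nu$ at every scale. The DG model on~$\Z^2$ is not expected to have such a phase, since it localizes once the periodicity becomes relevant. A random substrate changes this. A well-known symmetry (see Lemma~\ref{L:tilt}) gives
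\begin{equation}
\label{E:meancov}
\E\langle\phi_x;\phi_y\rangle=\beta^{-1}G(x,y)
\end{equation}
for all $\beta>0$. On average, the thermal fluctuations are thus those of the Gaussian Free Field (GFF) with stiffness~$\beta$, no matter how low the temperature is.

Cardy and Ostlund~\cite{CO} predicted that a phase transition nonetheless occurs. In our normalization, its location is $\beta=\pi$. For $\beta<\pi$ the surface should look like a GFF with a random mean. For $\beta>\pi$ it should be a glass, marked by sample-to-sample fluctuations of macroscopic response functions (Hwa and Fisher~\cite{HF}) and by squared logarithms in disorder covariances (Toner and DiVincenzo~\cite{TD}). We prove results of both kinds for every $\beta>\pi$.

\subsection{Fluctuations of the stiffness}
Let $\sL$ and $\sR$ denote the indicators of the left and right sides of~$\partial\Lambda_N$. The response that we measure is the interaction free energy between these sides,
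\begin{equation}
\label{E:CN}
C_N:=\log\frac{Z^{\sL+\sR}Z^0}{Z^{\sL}Z^{\sR}}.
\end{equation}
For a lattice GFF with stiffness~$\kappa$ and an arbitrary external field, the same quantity tends to $(\kappa/\pi)\log2$. We may therefore regard $\pi C_N/\log 2$ as the stiffness of the given sample.

\begin{theorem}[Failure of self-averaging]
\label{T:1}
For each $\beta>0$ we have $C_N\ge0$ and
\begin{equation}
\label{E:T1a}
\lim_{N\to\infty}\E\,C_N=\frac\beta\pi\log2,
\end{equation}
while, for all $N\ge1$,
\begin{equation}
\label{E:T1b}
\PP(C_N\le\log2)\ge\frac12\quad\text{and}\quad\E\,\e^{-C_N}\ge\frac12.
\end{equation}
Consequently,
\begin{equation}
\label{E:T1c}
\liminf_{N\to\infty}\Var(C_N)\ge1-2^{1-\beta/\pi},
\end{equation}
which is positive for all $\beta>\pi$.
\end{theorem}

In other words, the mean stiffness is~$\beta$, but at least half of the samples have stiffness no larger than~$\pi$. The bound \eqref{E:T1c} vanishes linearly as $\beta\downarrow\pi$, which is the onset predicted in~\cite{HF} for the variance of the susceptibility.

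The next result concerns the field in the bulk. Let $(\lambda_k,\psi_k)_{k\ge1}$ be the Dirichlet eigenvalues and orthonormal eigenfunctions of $-\Delta$ on $(0,1)^2$. For $b\in\{0,\sL,\sR,\sL+\sR\}$, let $u_b$ be the bounded harmonic function on $(0,1)^2$ with the corresponding boundary values. The GFF with stiffness $\kappa\in(0,\infty)$ and boundary condition~$b$, and its Wick-ordered squared width, are
\begin{equation}
\Phi_b:=u_b+\sum_{k\ge1}\frac{\xi_k}{\sqrt{\kappa\lambda_k}}\psi_k\quad\text{and}\quad S_b:=\sum_{k\ge1}\Bigl[(\Phi_b,\psi_k)^2-\frac1{\kappa\lambda_k}\Bigr],
\end{equation}
where the $\xi_k$'s are independent standard normals.

We say that the model has a \emph{free-field limit with stiffness~$\kappa$} along a sequence $N\to\infty$ if there are substrate-dependent $w\in\R^{\Lambda_N}$ and $c_N\in\R$ with the following property. For each of the four boundary conditions~$b$ and each continuous~$f$ on $[0,1]^2$, the laws under $P^{a,b}_{N,\beta}$ of
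\begin{equation}
\label{E:width}
\frac1{N^2}\sum_{x\in\Lambda_N}f\Bigl(\frac x{N+1}\Bigr)(\phi_x-w_x)\quad\text{and}\quad S(\phi):=\frac1{N^2}\sum_{x\in\Lambda_N}(\phi_x-w_x)^2-c_N
\end{equation}
converge weakly, in $\PP$-probability, to the laws of $(\Phi_b,f)$ and~$S_b$, respectively. This is the behavior expected for $\beta<\pi$, with $\kappa=\beta$ and $w=\langle\phi\rangle$. No restriction is placed on the size or regularity of the centering~$w$.

\begin{theorem}[Absence of a free-field limit]
\label{T:2}
If the model has a free-field limit with stiffness~$\kappa$ along some sequence, then $\beta\le\kappa\le\pi$. In particular, for $\beta>\pi$ there is no free-field limit, with any stiffness, along any sequence.
\end{theorem}

\subsection{Covariance structure}
We now turn to the squared logarithm. By a \emph{segment} we mean a set of consecutive vertices in $\{(i,1)\colon N/4\le i\le 3N/4\}$. For a segment~$I$, let $b_I$ be the indicator of the vertices of~$\partial\Lambda_N$ just below~$I$ and set
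\begin{equation}
X_I:=\sum_{x\in I}\langle\phi_x\rangle\quad\text{and}\quad F_I^\pm:=\frac1\beta\log\frac{Z^{\pm b_I}}{Z^0}.
\end{equation}
Thus $X_I$ is the mean force that the surface exerts on this part of the boundary, and $F^\pm_I$ is the free energy gained by raising or lowering this part by one unit.

\begin{theorem}[Squared logarithm]
\label{T:3}
Let $\beta>0$ and let $I$ and~$I'$ be disjoint adjacent segments with $\ell\ge3$ vertices each. Then
\begin{equation}
\label{E:T3}
\Cov(X_I,X_{I'})+\Cov(F^+_I,F^-_{I'})\ge\frac1{2\pi^2}\Bigl(1-\frac\pi\beta\Bigr)(\log\ell)^2-O(\log\ell\,\log\log\ell),
\end{equation}
uniformly in~$N$ and in the position of the segments.
\end{theorem}

For a Gaussian field with a deterministic covariance and a random mean, $F_I^\pm$ equals $\pm X_I$ plus a constant and the left-hand side of~\eqref{E:T3} vanishes. In a logarithmically rough phase one moreover expects each of the two terms to be $O(\log\ell)$. Theorem~\ref{T:3} shows that, as soon as $\beta>\pi$, one of them is at least of order $(\log\ell)^2$.

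Our last result shows that \eqref{E:meancov} misrepresents the correlations in a given sample. Write $\nabla_e\phi$ for the increment of~$\phi$ along an edge~$e$. For edges $e$ and~$f$ at distance~$r$, define
\begin{equation}
\label{E:gamma}
\gamma:=\begin{cases}
2\beta/\pi,&\text{if $e$ and $f$ both join a segment to $\partial\Lambda_N$},\\
\beta/\pi,&\text{if $e$ and $f$ are at distance at least $N/4$ from $\partial\Lambda_N$}.
\end{cases}
\end{equation}

\begin{theorem}[Typical correlations]
\label{T:4}
Let $\beta>0$. In both cases of \eqref{E:gamma}, as $r\to\infty$ and uniformly in~$N$,
\begin{equation}
\label{E:T4a}
\E\log\bigl|\langle\nabla_e\phi;\nabla_f\phi\rangle\bigr|\le-\gamma\log r+O(\log\log r).
\end{equation}
Moreover, there are absolute constants $c,C>0$ such that, for each $\delta\in(0,1)$,
\begin{equation}
\label{E:T4b}
\PP\Bigl(\bigl|\langle\nabla_e\phi;\nabla_f\phi\rangle\bigr|\le r^{-\delta\gamma}\Bigr)\ge\max\bigl\{c(1-\delta)^2,\,1-C\delta\bigr\}-o(1).
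\end{equation}
\end{theorem}

By \eqref{E:meancov}, the mean of this correlation decays with exponent~$2$. We have $\gamma>2$ along the boundary when $\beta>\pi$, and in the bulk when $\beta>2\pi$.

\subsection{Summary and main ideas}
Theorems~\ref{T:1}--\ref{T:4} exhibit the Cardy--Ostlund glass in the standard nearest-neighbor model, at all temperatures for which it is predicted. To our knowledge, none of these properties had been proved for this model at any positive temperature.

Two things are not proved here. One is the converse statement, that a free-field limit exists for $\beta<\pi$. The other is the conjecture that the variance of the height in the \emph{bulk} is of order $(\log N)^2$ for $\beta>\pi$. The squared logarithm in Theorem~\ref{T:3} concerns the boundary and does not imply that conjecture.

The proofs rest on a conflict between two facts. The shift invariance of the substrate makes the \emph{mean} free energy of any arrangement of boundary steps or dislocations equal to its GFF value. On the other hand, for \emph{each} substrate, integer height differences are carried by lines that can be exchanged between two copies of the system. This gives a Ptolemy-type inequality for partition functions, and the GFF values violate it precisely when $\beta>\pi$. Theorem~\ref{T:1} follows quickly. For Theorem~\ref{T:2} we carry the inequality into the bulk by the four functions theorem, using that the width is a sum of single-site terms.

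The same exchange of lines shows that two distant edges can be correlated only if a pair of dislocations placed at them is unusually cheap. An exact identity equates the left-hand side of~\eqref{E:T3} with the amount by which the pair is cheaper than average, summed over pairs of boundary points. One logarithm comes from the dislocation energy and the other from the sum.

\subsection{Outline}
Section~\ref{S:2} discusses earlier work. In Section~\ref{S:3} we pass to a representation by flows and prove the inequalities for a fixed substrate; see Theorem~\ref{T:fixed}. Theorems~\ref{T:1} and~\ref{T:2} are proved in Section~\ref{S:4}, Theorem~\ref{T:3} in Section~\ref{S:5} and Theorem~\ref{T:4} in Section~\ref{S:6}.

\section{Connections and references}
\label{S:2}

\subsection{Interfaces without disorder}
Fr\"ohlich and Spencer~\cite{FS} proved that the DG model on~$\Z^2$ is delocalized at high temperature. Convergence to the GFF was shown in that regime by Bauerschmidt, Park and Rodriguez~\cite{BPR}, and the recent preprint~\cite{OAI} treats the whole rough phase. Duminil-Copin, Kozlowski, Lammers and Manolescu~\cite{DKLM} obtained the same limit for a range of six-vertex models. Theorem~\ref{T:2} shows that a random substrate takes the DG model out of this universality class, in the sense made precise above.

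In the hierarchical models of~\cite{BH}, the coefficient of the covariance keeps its Gaussian value up to the critical point and departs from it afterwards. Here \eqref{E:meancov} forbids any such departure on average, so the transition has to be detected through fluctuations between samples.

\subsection{The Cardy--Ostlund phase}
The model \eqref{E:model} is the strong-pinning limit of the random-phase sine-Gordon model. In the physics literature one works with $\theta:=2\pi\phi$ and the energy $\frac K2\int|\nabla\theta|^2$, for which the predicted critical temperature is $T_{\mathrm c}=4\pi K$; see Perret, Ristivojevic, Le~Doussal, Schehr and Wiese~\cite{PRLSW}. Hence $\pi/\beta=T/T_{\mathrm c}$, and the factor $1-\pi/\beta$ in~\eqref{E:T3} is the reduced temperature. The paper~\cite{PRLSW} contains a two-loop calculation and simulations of the bulk squared logarithm. The fluctuations predicted in~\cite{HF} were observed numerically by Zeng, Leath and Hwa~\cite{ZLH}. The ``statistical tilt symmetry'' behind \eqref{E:meancov} is due to Schulz, Villain, Br\'ezin and Orland~\cite{SVBO}; see also~\cite{HF}.

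The closest rigorous work is that of Garban and Sep\'ulveda~\cite{GS}. They proved that, for $\beta$ small and uniformly in~$a$, the thermal covariance in~\eqref{E:model} dominates a multiple of~$G$. They also extended this to the random-phase sine-Gordon model, and drew attention to the conjectured low-temperature behavior. Surfaces with other types of disorder have been studied by Dario, Harel and Peled~\cite{DHP} and, at zero temperature, by Dembin, Elboim, Hadas and Peled~\cite{DEHP}.

\subsection{Switching arguments}
Exchanging paths between two copies of a system is a classical technique. For planar dimers it gives Kuo's condensation identity~\cite{Kuo}, which is the equality version of our four-point inequality. For height functions with convex interactions it takes the form of Sheffield's cluster swapping~\cite{She}. Counting orientations by pairing up half-edges is an idea found in Schrijver~\cite{Sch} and, for the XY model, in van Engelenburg and Lis~\cite{vEL}. The maximality of the number of Eulerian orientations, Lemma~\ref{L:orient}(2), is known; see Borb\'enyi and Csikv\'ari~\cite{BC}. The encoding of a discrete Gaussian weight in Section~\ref{S:3.4} is the fermionic proof of Jacobi's triple product identity. Finally, reading the stiffness off four boundary points is in the spirit of van der Pauw's method~\cite{vdP} for measuring the conductivity of a film.

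\section{Flow representation}
\label{S:3}

\subsection{Dislocations and their mean free energy}
Let $\Lambda_N^\star:=\{\frac12,\dots,N+\frac12\}^2$ be the dual grid. A function $\phi$ on $\Lambda_N\cup\partial\Lambda_N$ defines a flow $J_\phi$ on~$\Lambda_N^\star$: its value on an oriented edge is the value of~$\phi$ on the left minus the value on the right. We extend functions on~$\Lambda_N$ by zero and write $\dv$ for the net outflow at a vertex. For $q\colon\Lambda_N^\star\to\Z$ with zero sum, set
\begin{equation}
\label{E:Zq}
\ZZ(q)=\ZZ_a(q):=\sum_{n\colon\dv n=q}\e^{-\frac\beta2\|n+J_a\|^2},
\end{equation}
where $n$ runs over integer-valued flows and the norm counts each edge once. This is the partition function with dislocations of charge $q(z)$ at the vertices~$z$. It is $\Z^{\Lambda_N}$-periodic in~$a$.

The map $m\mapsto J_m$ is a bijection from the integer-valued functions with boundary values~$b$ onto the integer-valued flows with a certain divergence~$q_b$. Here $q_b$ is linear in~$b$, and
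\begin{equation}
\label{E:qb}
q_b=\delta_{z'}-\delta_z\quad\text{if $b$ is the indicator of the counterclockwise arc from $z$ to $z'$}.
\end{equation}
Hence $Z^b=\ZZ(q_b)$. We will use the notation
\begin{equation}
W(a):=\log\ZZ_a(0),\qquad\Psi(h):=\log\langle\e^{\beta(h,\phi)}\rangle,\quad h\in\R^{\Lambda_N},
\end{equation}
and, for $z,z'\in\Lambda_N^\star$,
\begin{equation}
D(z,z'):=\log\frac{\ZZ(0)^2}{\ZZ(\delta_z-\delta_{z'})\,\ZZ(\delta_{z'}-\delta_z)}.
\end{equation}
Let $\Reff$ be the effective resistance in~$\Lambda_N^\star$ with unit conductances. The tilt symmetry then reads:

\begin{lemma}
\label{L:tilt}
For all $h\in\R^{\Lambda_N}$,
\begin{equation}
\label{E:tilt}
\Psi(h)=\tfrac\beta2(h,Gh)+W(a-Gh)-W(a).
\end{equation}
In particular, $\E\Psi(h)=\frac\beta2(h,Gh)$ and \eqref{E:meancov} holds. Moreover,
\begin{equation}
\label{E:meanD}
\E\,D(z,z')=\beta\Reff(z,z').
\end{equation}
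\end{lemma}

\begin{proof}
Completing the square gives \eqref{E:tilt}. The function $W$ is smooth and periodic, so its mean is unchanged by deterministic shifts of~$a$. This gives $\E\Psi(h)$, and differentiating twice gives \eqref{E:meancov}.

Next fix an integer-valued flow $n_0$ with divergence $q:=\pm(\delta_z-\delta_{z'})$, and let $i_q$ be the electric current with the same divergence. Then $n_0-i_q$ is divergence free and so equals $J_u$ for some $u\in\R^{\Lambda_N}$. As $i_q$ is orthogonal to all divergence-free flows and $\|i_q\|^2=\Reff(z,z')$, we have $\ZZ_a(q)=\e^{-\frac\beta2\Reff(z,z')}\ZZ_{a+u}(0)$. Taking logarithms and expectations yields~\eqref{E:meanD}.
\end{proof}

We record two standard facts. First, the FKG inequality~\cite{FKG} applies to \eqref{E:model} in any external field, and so
\begin{equation}
\label{E:FKG}
\frac{\partial^2\Psi}{\partial h_x\partial h_y}(h)\ge0,\quad x,y\in\Lambda_N,\ h\in\R^{\Lambda_N}.
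\end{equation}
Second, by reflection, the Green function of $\Lambda_N^\star$ is a sum of four images of the Green function of the torus of side $2N+2$. The latter equals $\frac1{2\pi}\log\frac N{1+|z|}+O(1)$ at displacement~$z$. It follows that
\begin{equation}
\label{E:Reff}
\Reff(z,z')=\frac k\pi\log\bigl(1+|z-z'|\bigr)+O(1),
\end{equation}
with $k=1$ if $z$ and~$z'$ are at distance at least $N/4-2$ from the boundary, and with $k=2$ if they lie on the bottom side of $\Lambda_N^\star$ at distance at least $N/4-2$ from the corners.

\subsection{Results for a fixed substrate}
The integrality of the heights enters our proofs through:

\begin{theorem}[Switching inequalities]
\label{T:fixed}
Let $\beta>0$. The following holds for all $N\ge1$ and all $a\in\R^{\Lambda_N}$.
\begin{enumerate}
\item Let $z_1,\dots,z_4\in\Lambda_N^\star$ be distinct, let $q\colon\Lambda_N^\star\to\Z$ have sum $-2$ and put $\ZZ_{ij}:=\ZZ(q+\delta_{z_i}+\delta_{z_j})$. Then
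\begin{equation}
\label{E:Ptolemy}
\ZZ_{13}\ZZ_{24}\le\ZZ_{12}\ZZ_{34}+\ZZ_{14}\ZZ_{23}.
\end{equation}
\item $D(z,z')\ge0$ for all $z,z'\in\Lambda_N^\star$.
\item Let $e$ and~$f$ be distinct edges of $\Lambda_N^\star$, and let $z\ne z'$ be endpoints of $e$ and~$f$, respectively. Then
\begin{equation}
\label{E:covD}
\bigl|\langle J_\phi(e);J_\phi(f)\rangle\bigr|\le C\bigl(1+D(z,z')\bigr)^2\e^{-D(z,z')},
\end{equation}
where $C$ depends only on~$\beta$.
\end{enumerate}
\end{theorem}

\subsection{Counting orientations}
Each part of the theorem will be reduced to a statement about a finite multigraph~$H$ without loops. Write $O_H(p)$ for the number of orientations of~$H$ in which the out-degree minus the in-degree equals $p(z)$ at each vertex~$z$. The orientations counted by $O_H(0)$ are called Eulerian. Given a reference direction on an edge~$\alpha$, let $s_\alpha=\pm1$ record whether the orientation agrees with it.

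\begin{lemma}
\label{L:orient}
Let $z_1,\dots,z_4$ be distinct vertices, abbreviate $\delta_i:=\delta_{z_i}$, and let $z\ne z'$. Then:
\begin{enumerate}
\item $O_H(\delta_1+\delta_3-\delta_2-\delta_4)\le O_H(\delta_1+\delta_2-\delta_3-\delta_4)+O_H(\delta_1+\delta_4-\delta_2-\delta_3)$.
\item $O_H(2\delta_z-2\delta_{z'})\le O_H(0)$.
\item If $\alpha\ne\alpha'$ are edges incident with $z$ and~$z'$, respectively, then the sum of $s_\alpha s_{\alpha'}$ over all Eulerian orientations is at most $2O_H(2\delta_z-2\delta_{z'})$ in absolute value.
\end{enumerate}
\end{lemma}

\begin{proof}
A \emph{routing} is a choice, at each vertex, of a matching of its half-edges that leaves at most one of them unmatched. It decomposes $H$ into closed and open trails. We call a routing \emph{compatible} with an orientation if each matched pair consists of one incoming and one outgoing half-edge. An orientation with $|p|\le1$ everywhere is compatible with exactly
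\begin{equation}
\mathfrak n:=\prod_v\lceil\tfrac12\deg(v)\rceil!
\end{equation}
routings.

(1) We may assume that $z_1,\dots,z_4$ are exactly the vertices of odd degree, for otherwise all terms vanish. Each routing then has two open trails, which join these vertices in pairs. Let $P_j$ be the sum of $2^{\#\{\text{closed trails}\}}$ over the routings that join $z_1$ to~$z_j$. A compatible orientation is a choice of direction on each trail, and an open trail must run from a vertex with $p=1$ to one with $p=-1$. Counting compatible pairs in two ways shows that the three terms in~(1), multiplied by~$\mathfrak n$, equal $P_2+P_4$, $P_3+P_4$ and $P_2+P_3$, respectively. This gives the claim.

(2) We may assume that all degrees are even. The coefficient of $\prod_vt_v^{k_v}$ in the polynomial $\prod_{\{u,v\}\in H}(t_u+t_v)$ counts the orientations with out-degrees~$k_v$. This polynomial is stable; that is, it has no zeros when all variables lie in the open upper half-plane. Differentiating a stable polynomial, or setting a variable to a real value, produces a polynomial that is stable or zero~\cite[Lemma~2.4]{Wag}. Extract the coefficient of $t_v^{\deg(v)/2}$ for all $v\ne z,z'$ and set $t_{z'}:=1$. The result is a real-rooted polynomial in~$t_z$ whose consecutive coefficients are $o_k:=O_H(2k\delta_z-2k\delta_{z'})$. Newton's inequalities give $o_1o_{-1}\le o_0^2$, and reversing all edges shows $o_{-1}=o_1$.

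(3) Again assume that all degrees are even. The sum in question, multiplied by~$\mathfrak n$, is the sum of $s_\alpha s_{\alpha'}$ over compatible pairs of a routing and an orientation. Routings in which $\alpha$ and~$\alpha'$ lie on different trails contribute zero, as one of these trails can be reversed. It thus suffices to bound the number of compatible pairs in which they lie on the same trail.

Given such a pair, undo the match of~$\alpha$ at~$z$ and the match of~$\alpha'$ at~$z'$. The trail splits into one from $z$ to~$z'$ and one from $z'$ to~$z$. Reverse the latter. This map is at most two-to-one. It produces an orientation counted by $O_H(2\delta_z-2\delta_{z'})$, along with a matching of incoming to outgoing half-edges. The unmatched half-edges are two outgoing ones at~$z$, including that of~$\alpha$, and two incoming ones at~$z'$, including that of~$\alpha'$. For a given orientation there are at most $\mathfrak n$ such matchings. Indeed, if $\deg(z)=2d$, then the $d-1$ incoming half-edges at~$z$ are matched into the $d$ outgoing ones other than~$\alpha$, which can be done in $d!$ ways; the same applies at~$z'$. The number of pairs is therefore at most $2\mathfrak n\,O_H(2\delta_z-2\delta_{z'})$.
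\end{proof}

\subsection{Proof of Theorem~\ref{T:fixed}}
\label{S:3.4}
We first express a flow as a set of arcs. The construction applies to the sum \eqref{E:Zq} on any finite graph, with any real flow~$A$ in place of~$J_a$.

Fix a reference direction on each edge~$e$ and replace $e$ by parallel arcs $(e,j)$ with $j\in\Z+\frac12$. The arc $(e,j)$ points along~$e$ if $j>0$ and against~$e$ if $j<0$, and it has weight $\exp\{-\beta\,\mathrm{sign}(j)(j+A_e)\}$. The weight of a finite set~$\omega$ of arcs is the product of the weights of its arcs. Its flow $n_e$ is the number of its arcs along~$e$ minus the number against~$e$.

Let $\omega_e\subseteq\Z+\frac12$ be the part of $\omega$ over~$e$, and let $[n]$ be the set of half-integers between $0$ and~$n$. Shifting a symmetric difference by~$-n_e$, define $\eta_e:=(\omega_e\triangle[n_e])-n_e$. The map $\omega_e\mapsto(n_e,\eta_e)$ is a bijection onto the pairs formed by an integer and a finite set with equally many positive and negative elements. The weight of~$\omega_e$ is
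\begin{equation}
\label{E:triple}
\exp\Bigl\{-\beta\bigl(\tfrac12n_e^2+n_eA_e\bigr)\Bigr\}\exp\Bigl\{-\beta\sum_{j\in\eta_e}|j|\Bigr\}.
\end{equation}
It follows that, up to a factor independent of~$q$, $\ZZ(q)$ is the total weight of the sets~$\omega$ whose flow has divergence~$q$. In the resulting probability measure, the $\eta_e$'s are independent of the flow. Since $\prod_j(1+\e^{t-\beta|j|})<\infty$ for all~$t$, the size $|\eta_e|$ has all exponential moments, and these depend only on~$\beta$.

Now consider two sets $\omega,\omega'$ and the multigraph $H:=\omega\triangle\omega'$. Orient $H$ by keeping the directions of the arcs in~$\omega$ and reversing those in~$\omega'$. With $H$ and $\omega\cap\omega'$ fixed, this is a bijection between pairs and orientations of~$H$. The product of the two weights and the sum of the two divergences do not depend on the orientation. The difference of the divergences is the out-degree minus the in-degree. Summing over $\omega\cap\omega'$, we get
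\begin{equation}
\label{E:double}
\ZZ(q)\ZZ(q')=\sum_H\mathfrak m_{q+q'}(H)\,O_H(q-q')
\end{equation}
for some $\mathfrak m_{q+q'}(H)\ge0$ that depend on $q$ and~$q'$ only through their sum.

\begin{proof}[Proof of Theorem~\ref{T:fixed}]
The three products in \eqref{E:Ptolemy} have the same sum of divergences, so part~(1) follows from \eqref{E:double} and Lemma~\ref{L:orient}(1). In the same way, Lemma~\ref{L:orient}(2) shows that, on any finite connected graph,
\begin{equation}
\label{E:logconc}
k\mapsto\ZZ(k\delta_z-k\delta_{z'})\quad\text{is log-concave on }\Z.
\end{equation}
This includes part~(2).

For part~(3), let $\omega$ and~$\omega'$ be independent samples with divergence zero. Denote their flows by $n$ and~$n'$, and write $P$ and~$E$ for their law and expectation. Then
\begin{equation}
\label{E:tworep}
2\langle J_\phi(e);J_\phi(f)\rangle=E\bigl[(n_e-n_e')(n_f-n_f')\bigr].
\end{equation}
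Let $M_e$ be the number of arcs of~$H$ over~$e$. We first bound its tail. The probability that $n_e=k$ is proportional to $\e^{-\frac\beta2(k+A_e)^2}$ times a partition function on the connected graph $\Lambda_N^\star\smallsetminus\{e\}$. The latter is log-concave in~$k$ by~\eqref{E:logconc}. Comparing the pair $(k,k')$ with $(\lceil\frac{k+k'}2\rceil,\lfloor\frac{k+k'}2\rfloor)$ and summing over $k+k'$ gives
\begin{equation}
P(n_e-n_e'=j)\le\e^{-\beta(j^2-1)/4},\quad j\in\Z.
\end{equation}
Since $M_e\le|n_e-n_e'|+|\eta_e|+|\eta_e'|$, we conclude that $E\,\e^{2M_e+2M_f}\le C$.

Given $H$, the orientation is uniform among the Eulerian ones, and $n_e-n_e'$ is the sum of $s_\alpha$ over the arcs $\alpha\in H$ over~$e$. Put $\varrho:=O_H(2\delta_z-2\delta_{z'})/O_H(0)$. Lemma~\ref{L:orient}(3) shows
\begin{equation}
\Bigl|E\bigl[(n_e-n_e')(n_f-n_f')\,\big|\,H\bigr]\Bigr|\le M_eM_f\min\{1,2\varrho\},
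\end{equation}
while \eqref{E:double} gives $E\varrho=\e^{-D(z,z')}$. We now split according to whether $\max\{M_e,M_f\}$ exceeds a number $t\ge0$. This bounds the absolute value of~\eqref{E:tworep} by
\begin{equation}
2t^2\e^{-D(z,z')}+\e^{-t}E\,\e^{2M_e+2M_f}.
\end{equation}
The choice $t:=D(z,z')$ yields \eqref{E:covD}.
\end{proof}

\section{Stiffness and free-field limits}
\label{S:4}

\subsection{Proof of Theorem~\ref{T:1}}
We begin with a calculation in the continuum. For $\mu\ge0$, set $k_j:=\sqrt{\pi^2j^2+\mu}$ and
\begin{equation}
\label{E:umu}
u^\mu_{\sR}(s,t):=\sum_{j\text{ odd}}\frac4{\pi j}\,\frac{\sinh(k_js)}{\sinh(k_j)}\sin(\pi jt),
\end{equation}
with $j$ running over positive odd integers. This function solves $\Delta u=\mu u$ in $(0,1)^2$ with boundary values~$\sR$. The flux of $u_{\sR}=u^0_{\sR}$ through the left side is
\begin{equation}
\label{E:log2}
\sum_{j\text{ odd}}\frac8{\pi j\sinh(\pi j)}=\frac1\pi\int_{-\infty}^{-1}\int_0^1\frac{\dd y\,\dd x}{(x-y)^2}=\frac{\log2}\pi.
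\end{equation}
The first equality holds because the flux is conformally invariant and, by symmetry, the square can be mapped onto the upper half-plane with its corners sent to $-1$, $0$, $1$ and~$\infty$.

\begin{proof}[Proof of Theorem~\ref{T:1}]
Let $h$ and~$h'$ be the indicators of the first and last columns of~$\Lambda_N$. Expanding the squares on the boundary edges gives $C_N=\Psi(h+h')-\Psi(h)-\Psi(h')$. Hence $C_N\ge0$ by~\eqref{E:FKG}, and $\E\,C_N=\beta(h,Gh')$ by Lemma~\ref{L:tilt}. Separation of variables yields
\begin{equation}
(h,Gh')=\sum_{j\le N,\ j\text{ odd}}\frac2{N+1}\cot^2\Bigl(\frac{\pi j}{2N+2}\Bigr)\frac{\sinh(\vartheta_j)}{\sinh((N+1)\vartheta_j)},
\end{equation}
where $\vartheta_j>0$ obeys $\cosh\vartheta_j=2-\cos\frac{\pi j}{N+1}$. The $j$-th term is at most $8/(\pi j)^2$ and tends to the $j$-th term in~\eqref{E:log2}. This proves~\eqref{E:T1a}.

Let $z_1,\dots,z_4$ be the corners of~$\Lambda_N^\star$, listed counterclockwise from the bottom left, and take $q:=-\delta_{z_2}-\delta_{z_4}$ in Theorem~\ref{T:fixed}(1). Writing $\mathsf B$ and~$\mathsf T$ for the indicators of the bottom and top sides, \eqref{E:qb} gives
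\begin{equation}
\begin{gathered}
\ZZ_{24}=Z^0,\qquad\ZZ_{13}=Z^{\sL+\sR}=Z^{-\mathsf B-\mathsf T},\\
\ZZ_{12}=Z^{\sL},\quad\ZZ_{34}=Z^{\sR},\quad\ZZ_{14}=Z^{-\mathsf B},\quad\ZZ_{23}=Z^{-\mathsf T}.
\end{gathered}
\end{equation}
Let $C_N'$ be defined as in \eqref{E:CN} with $-\mathsf B$ and $-\mathsf T$ in place of $\sL$ and~$\sR$. Then \eqref{E:Ptolemy} becomes
\begin{equation}
\e^{-C_N}+\e^{-C_N'}\ge1.
\end{equation}
The law of $a$ modulo~$1$ is invariant under rotations of the box and under $a\mapsto-a$. Thus $C_N'$ has the same law as~$C_N$, and both bounds in~\eqref{E:T1b} follow.

Finally, Taylor's theorem gives $\e^{-x}\le\e^{-y}-\e^{-y}(x-y)+\frac12(x-y)^2$ for $x,y\ge0$. Taking $x:=C_N$ and $y:=\E\,C_N$, we get $\frac12\le\e^{-\E C_N}+\frac12\Var(C_N)$. In light of \eqref{E:T1a}, this is~\eqref{E:T1c}.
\end{proof}

\subsection{Proof of Theorem~\ref{T:2}}
We use the four functions theorem of Ahlswede and Daykin~\cite{AD}. It states that if non-negative functions on $a+\Z^{\Lambda_N}$ obey
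\begin{equation}
f_1(\phi)f_2(\phi')\le f_3(\phi\vee\phi')f_4(\phi\wedge\phi')
\end{equation}
for all $\phi$ and~$\phi'$, then $(\sum f_1)(\sum f_2)\le(\sum f_3)(\sum f_4)$. (The version for finite lattices extends by monotone convergence.) The following consequence involves only bounded test functions, so that it passes to weak limits.

\begin{lemma}
\label{L:AD}
Let $t,K,L>0$ and let $S$ be as in \eqref{E:width}. Suppose that $0\le f(s)\le\e^{-ts}1_{[-K,K]}(s)$ and put $g(s):=\e^{-t\bar s}$, where $\bar s$ is the point of $[-L-2K,L]$ closest to~$s$. Then
\begin{equation}
\label{E:AD}
\langle f(S)\rangle^{\sL}\langle f(S)\rangle^{\sR}\le\e^{C_N}\langle g(S)\rangle^{\sL+\sR}\langle g(S)\rangle^0.
\end{equation}
\end{lemma}

\begin{proof}
We claim that $f(s_1)f(s_2)\le g(s_3)g(s_4)$ whenever $s_1+s_2=s_3+s_4$. We may assume $s_1+s_2\ge-2K$, and it suffices to check that $\bar s_3+\bar s_4\le s_1+s_2$. If $s_3,s_4\ge-L-2K$, then $\bar s_3\le s_3$ and $\bar s_4\le s_4$. Otherwise $\bar s_3+\bar s_4\le-L-2K+L=-2K$. The claim follows.

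As $S$ is a sum of single-site terms, $S(\phi)+S(\phi')=S(\phi\vee\phi')+S(\phi\wedge\phi')$. Moreover, replacing two configurations by their maximum and minimum does not increase the sum of their energies, and it turns the boundary conditions $\sL$ and~$\sR$ into $\sL+\sR$ and~$0$. The four functions theorem thus applies to the Boltzmann weights multiplied by $f(S)$, $f(S)$, $g(S)$ and $g(S)$. Dividing by $Z^{\sL}Z^{\sR}$ gives~\eqref{E:AD}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:2}]
We first show $\kappa\ge\beta$. Take the test function~$\psi_1$ in \eqref{E:width} and let $V_N$ be the thermal variance of the resulting linear statistic for $b=0$. Since $x\mapsto\psi_1(x/(N+1))$ is an eigenvector of~$G$, \eqref{E:meancov} gives $\E V_N\to(\beta\lambda_1)^{-1}$. Pass to a subsequence along which the assumed weak convergence holds almost surely. Then $\liminf V_N\ge(\kappa\lambda_1)^{-1}$ a.s., and Fatou's lemma yields $\kappa\ge\beta$.

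For the upper bound, take $f$ continuous in Lemma~\ref{L:AD}. The four thermal averages in~\eqref{E:AD} converge in probability to constants, while $\e^{C_N}\le2$ with probability at least~$\frac12$. Writing $E$ for the expectation over the~$\xi_k$'s, we conclude that
\begin{equation}
Ef(S_{\sL})\,Ef(S_{\sR})\le2\,Eg(S_{\sL+\sR})\,Eg(S_0).
\end{equation}
Note that $g(s)\le\e^{-ts}+\e^{-tL}$. Let $L\to\infty$ and then let $f$ increase to $s\mapsto\e^{-ts}$. With $\mathcal M_b:=E\,\e^{-tS_b}$, this gives
\begin{equation}
\label{E:MM}
\mathcal M_{\sL}\mathcal M_{\sR}\le2\,\mathcal M_{\sL+\sR}\mathcal M_0.
\end{equation}

Set $\mu:=2t/\kappa$. Since $\sum_k\lambda_k^{-2}<\infty$, we have $\mathcal M_0<\infty$, and Gaussian integration shows
\begin{equation}
\mathcal M_b=\mathcal M_0\exp\Bigl\{-\frac{\kappa\mu}2\sum_{k\ge1}\frac{\lambda_k}{\lambda_k+\mu}(u_b,\psi_k)^2\Bigr\}.
\end{equation}
The function in \eqref{E:umu} equals $u_{\sR}-\mu(\mu-\Delta)^{-1}u_{\sR}$, so its coefficients are $\frac{\lambda_k}{\lambda_k+\mu}(u_{\sR},\psi_k)$. Hence \eqref{E:MM} says that $\kappa\mu(u_{\sL},u^\mu_{\sR})\le\log2$. Using $u_{\sL}(s,t)=u_{\sR}(1-s,t)$ and integrating the series term by term, we find
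\begin{equation}
\mu(u_{\sL},u_{\sR}^\mu)=\sum_{j\text{ odd}}\frac8{\pi^2j^2}\Bigl(\frac{\pi j}{\sinh(\pi j)}-\frac{k_j}{\sinh(k_j)}\Bigr).
\end{equation}
By \eqref{E:log2}, this tends to $\frac1\pi\log2$ as $\mu\to\infty$. Therefore $\kappa\le\pi$.
\end{proof}

\section{Asymptotic covariance structure}
\label{S:5}

\subsection{An exact identity}
Label the vertices of the two segments as $I=\{x_1,\dots,x_\ell\}$ and $I'=\{y_1,\dots,y_\ell\}$, starting where the segments meet and moving outwards. For $s,t\in[0,\ell]$, define
\begin{equation}
h_{s,t}:=\int_0^s\delta_{x_{\lceil u\rceil}}\dd u+\int_0^t\delta_{y_{\lceil u\rceil}}\dd u\in\R^{\Lambda_N}.
\end{equation}
This is the indicator of a segment when $s$ and~$t$ are integers. Abbreviate $K_{ij}:=\langle\phi_{x_i};\phi_{y_j}\rangle$ and
\begin{equation}
Y(h):=\Psi(h)+\Psi(-h)-\beta(h,Gh).
\end{equation}
Note that $\E Y(h)=0$. The link between disorder covariances and thermal ones is provided by:

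\begin{proposition}
\label{P:identity}
For all $\beta>0$,
\begin{equation}
\label{E:identity}
\Cov(X_I,X_{I'})+\Cov(F_I^+,F_{I'}^-)=\frac12\int_0^\ell\!\!\int_0^\ell\E\bigl[K_{\lceil s\rceil\lceil t\rceil}\,Y(h_{s,t})\bigr]\dd s\,\dd t.
\end{equation}
\end{proposition}

\begin{proof}
Put $U(h):=W(a-Gh)$. By the shift invariance of the substrate, $U$ is a stationary random function on $\R^{\Lambda_N}$ with bounded derivatives of all orders. Thus $\Cov(U(h),U(h'))=\Gamma(h-h')$ for a smooth even function~$\Gamma$. Writing $\partial_x$ for the derivative with respect to~$h_x$, \eqref{E:tilt} gives
\begin{equation}
\begin{gathered}
\beta\langle\phi_x\rangle=\partial_xU(0),\qquad\beta^2\langle\phi_x;\phi_y\rangle=\beta G(x,y)+\partial_x\partial_yU(0),\\
Y(h)=U(h)+U(-h)-2U(0).
\end{gathered}
\end{equation}
It follows that $\beta^2\Cov(\langle\phi_x\rangle,\langle\phi_y\rangle)=-\partial_x\partial_y\Gamma(0)$ and
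\begin{equation}
\label{E:KY}
\tfrac12\beta^2\,\E\bigl[\langle\phi_x;\phi_y\rangle Y(h)\bigr]=\partial_x\partial_y\Gamma(h)-\partial_x\partial_y\Gamma(0).
\end{equation}
Take $x:=x_{\lceil s\rceil}$, $y:=y_{\lceil t\rceil}$ and $h:=h_{s,t}$, and integrate over $s$ and~$t$. The second term on the right contributes $\beta^2\Cov(X_I,X_{I'})$. The first term equals $\partial_s\partial_t\Gamma(h_{s,t})$ for non-integer $s$ and~$t$, and so it contributes
\begin{equation}
\Gamma(1_I+1_{I'})-\Gamma(1_I)-\Gamma(1_{I'})+\Gamma(0)=\Cov\bigl(\Psi(1_I),\Psi(-1_{I'})\bigr).
\end{equation}
Expanding the squares on the boundary edges shows that, for any segment~$I$,
\begin{equation}
\label{E:FPsi}
\beta F_I^\pm=\Psi(\pm1_I)-\tfrac12\beta|I|.
\end{equation}
The last covariance thus equals $\beta^2\Cov(F_I^+,F_{I'}^-)$, and the claim follows.
\end{proof}

\subsection{Proof of Theorem~\ref{T:3}}
We now bound the integrand in \eqref{E:identity}. It is here that we need to be at the boundary. The increment of~$\phi$ along a boundary edge is a height, and so the correlation of two such increments is non-negative.

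\begin{lemma}
\label{L:integrand}
Let $s,t\in(0,\ell]$ and put $i:=\lceil s\rceil$, $j:=\lceil t\rceil$ and $m:=\max\{i,j\}$. Then
\begin{equation}
\label{E:integrand}
\E\bigl[K_{ij}Y(h_{s,t})\bigr]\ge G(x_i,y_j)\Bigl[\Bigl(\frac2\pi-\frac2\beta\Bigr)\log m-C\log\log(2+m)\Bigr]-\frac C{m^2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $h:=h_{s,t}$, and let $h^\circ:=h_{i-1,j-1}$ be the indicator of the vertices strictly between $x_i$ and~$y_j$. By \eqref{E:FKG}, the function $\Psi(h)+\Psi(-h)$ is non-decreasing in each coordinate on the set $h\ge0$. The maximum principle gives $0\le Gh^\circ\le Gh\le1$, so
\begin{equation}
(h,Gh)-(h^\circ,Gh^\circ)=\bigl(h-h^\circ,G(h+h^\circ)\bigr)\le4.
\end{equation}
Hence $Y(h)\ge Y(h^\circ)-4\beta$.

Let $z,z'\in\Lambda_N^\star$ be the ends of the boundary arc below the support of~$h^\circ$, with $z=z'$ if $h^\circ=0$, and write $D:=D(z,z')$. By \eqref{E:qb} and \eqref{E:FPsi}, the sum $Y(h^\circ)+D$ is deterministic. It thus equals its mean, which is $\beta\Reff(z,z')$. Using \eqref{E:Reff} we obtain
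\begin{equation}
\label{E:Ylower}
Y(h)\ge\frac{2\beta}\pi\log m-D-C.
\end{equation}

We have $K_{ij}\ge0$ by \eqref{E:FKG} and $\E K_{ij}=\beta^{-1}G(x_i,y_j)$ by~\eqref{E:meancov}. The vertices $z$ and~$z'$ are endpoints of the edges dual to the boundary edges at $x_i$ and~$y_j$. So either $z=z'$ and $D=0$, or \eqref{E:covD} gives $K_{ij}\le C(1+D)^2\e^{-D}$. In both cases, for any $L\ge0$,
\begin{equation}
\E[K_{ij}D]\le L\,\E K_{ij}+C\sup_{u\ge L}(1+u)^3\e^{-u}.
\end{equation}
For $L:=2\log m+3\log\log(2+m)$, the supremum is $O(m^{-2})$. Multiplying \eqref{E:Ylower} by $K_{ij}$ and taking expectations now yields \eqref{E:integrand}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:3}]
Taking expectations in \eqref{E:FPsi} and comparing with \eqref{E:meanD} shows that, for any segment~$I$, the quantity $|I|-(1_I,G1_I)$ is the effective resistance between the ends of the arc below~$I$. By \eqref{E:Reff}, it equals $\frac2\pi\log|I|+O(1)$. Applying this to $\{x_1,\dots,x_m\}$, to $\{y_1,\dots,y_m\}$ and to their union, we get
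\begin{equation}
g_m:=\sum_{i,j\le m}G(x_i,y_j)=\frac1\pi\log m+O(1),\quad1\le m\le\ell.
\end{equation}
Summation by parts then gives
\begin{equation}
\begin{aligned}
\sum_{i,j\le\ell}G(x_i,y_j)\log\max\{i,j\}&=\sum_{m=1}^{\ell-1}(g_\ell-g_m)\log\frac{m+1}m\\
&=\frac1{2\pi}(\log\ell)^2+O(\log\ell).
\end{aligned}
\end{equation}
Now insert Lemma~\ref{L:integrand} in Proposition~\ref{P:identity}. Since $G\ge0$, the two error terms in~\eqref{E:integrand} sum to $O(\log\ell\,\log\log\ell)$ and $O(\log\ell)$, respectively. The coefficient of $(\log\ell)^2$ in the main term is
\begin{equation}
\frac12\Bigl(\frac2\pi-\frac2\beta\Bigr)\frac1{2\pi}=\frac1{2\pi^2}\Bigl(1-\frac\pi\beta\Bigr),
\end{equation}
as claimed.
\end{proof}

\section{Typical correlations}
\label{S:6}

\subsection{Log-concavity of the averaged law}
By \eqref{E:covD}, correlations are small when $D$ is large. To prove Theorem~\ref{T:4} we must show that the mean \eqref{E:meanD} is not due to rare substrates. We use that the law of~$\phi$, once averaged over the substrate, is log-concave. The argument is a version of Berwald's reverse H\"older inequality~\cite{Ber}.

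\begin{lemma}
\label{L:Berwald}
There are absolute constants $c,C>0$ such that, if $D:=D(z,z')$ obeys $\E D\ge1$, then for all $\delta\in(0,1)$,
\begin{equation}
\label{E:Berwald}
\PP(D\ge\delta\,\E D)\ge\max\Bigl\{c(1-\delta)^2,\ 1-C\delta-\frac C{\E D}\Bigr\}.
\end{equation}
\end{lemma}

\begin{proof}
For $k\in\{-1,0,1\}$ and $\phi\in\R^{\Lambda_N}$, let
\begin{equation}
\Theta_k(\phi):=\e^{\frac\beta2\|J_\phi\|^2}\ZZ_\phi(k\delta_z-k\delta_{z'})=\sum_{n\colon\dv n=k\delta_z-k\delta_{z'}}\e^{-\beta(n,J_\phi)-\frac\beta2\|n\|^2}.
\end{equation}
Combining the integral over~$a$ with the sum over $a+\Z^{\Lambda_N}$ shows that the averaged law of~$\phi$ is $\Theta_0(\phi)^{-1}\dd\phi$. By periodicity, $D$ is the function $\log(\Theta_0^2/(\Theta_1\Theta_{-1}))$ of the sample~$\phi$.

Sums of exponentials of affine functions are log-convex, so the set
\begin{equation}
\mathcal K:=\bigl\{(\phi,s,\tau)\colon\Theta_0(\phi)+\e^\tau\Theta_1(\phi)+\e^{-\tau}\Theta_{-1}(\phi)\le\e^s\bigr\}
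\end{equation}
is convex. Its projection along~$\tau$ is the set where $\e^s\ge\Theta_0(1+2\e^{-D/2})$. Let $\PP'$ be the probability measure on this projection with density proportional to $\e^{-s}$. This measure is log-concave. Under~$\PP'$, the variable
\begin{equation}
\zeta:=s-\log\bigl(\Theta_0(1+2\e^{-D/2})\bigr)
\end{equation}
is a standard exponential independent of~$\phi$. Since $D\ge0$, the density of the $\PP'$-law of~$\phi$ with respect to the averaged law lies between $\frac13$ and~$3$.

Let $T=T(\phi,s)$ be the length of the interval $\{\tau\colon(\phi,s,\tau)\in\mathcal K\}$. It is a concave function on the projection, and solving for the ends of the interval gives
\begin{equation}
\cosh(T/2)=\e^\zeta+\tfrac12(\e^\zeta-1)\e^{D/2}.
\end{equation}
In particular,
\begin{equation}
\label{E:TD}
D\,1_{\{\zeta\ge\log3\}}\le T\le D+2\zeta+2\log3.
\end{equation}
By Pr\'ekopa's theorem~\cite{Pre}, marginals of log-concave functions are log-concave. Hence $Q(t):=\PP'(T\ge t)$ is log-concave on $[0,\infty)$. As $Q(0)=1$, we have $Q(t+t')\le Q(t)Q(t')$, and integrating over $t,t'\ge0$ gives $\E'T^2\le2(\E'T)^2$. With the help of \eqref{E:TD} this shows
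\begin{equation}
\E D^2\le9\,\E'T^2\le18(3\E D+5)^2.
\end{equation}
The Paley--Zygmund inequality now yields the first bound in \eqref{E:Berwald}.

That bound and \eqref{E:TD} give $Q(\frac12\E D)\ge c'$ for an absolute constant $c'>0$. By log-concavity, $Q(t)\ge(c')^{2t/\E D}$ for $t\le\frac12\E D$, and so $1-Q(t)\le C't/\E D$ for all $t\ge0$. On the event $\{D<t,\,\zeta\le1\}$ we have $T<t+5$. Therefore
\begin{equation}
\PP(D<t)\le\frac3{1-\e^{-1}}\bigl(1-Q(t+5)\bigr)\le C''\,\frac{t+5}{\E D}.
\end{equation}
Taking $t:=\delta\,\E D$ proves the second bound.
\end{proof}

\subsection{Proof of Theorem~\ref{T:4}}
It remains to put the pieces together.

\begin{proof}[Proof of Theorem~\ref{T:4}]
Let $z$ and~$z'$ be endpoints of the edges dual to $e$ and~$f$, and let $D:=D(z,z')$. In both cases of \eqref{E:gamma}, formulas \eqref{E:meanD} and~\eqref{E:Reff} give $\E D=\gamma\log r+O(1)$. Taking logarithms in \eqref{E:covD} and applying Jensen's inequality, we get
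\begin{equation}
\E\log\bigl|\langle\nabla_e\phi;\nabla_f\phi\rangle\bigr|\le-\E D+2\log(1+\E D)+O(1),
\end{equation}
which is \eqref{E:T4a}. Next fix $\delta'\in(\delta,1)$. For $r$ large, the right-hand side of~\eqref{E:covD} is at most $r^{-\delta\gamma}$ on the event $\{D\ge\delta'\E D\}$. Applying Lemma~\ref{L:Berwald}, and letting $r\to\infty$ and then $\delta'\downarrow\delta$, gives~\eqref{E:T4b}.
\end{proof}

\end{document}
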